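\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\Cone}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\Op}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Finite time singularities for scalar gradient flows]{Finite time singularities for scalar gradient flows\\ of uniformly convex energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

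\begin{abstract}
We show that, in dimension four and higher, a smooth solution to the gradient flow of a scalar, autonomous, uniformly convex energy can cease to be differentiable in finite time. The example is built from the Schatten norms of $2\times2$ matrices. For these norms we also obtain non-differentiable $p$-harmonic functions and heat flows. Approximating them, we prove that the $C^{p'}$-regularity conjecture, recently established for the $p$-Laplacian, fails for every $p>2$ for real analytic, uniformly convex norms.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the continuity of the spatial gradient of solutions to the scalar equation
\begin{equation}\label{eq}
u_t-\divergence DF(Du)=0\qquad\text{in }\Omega\times(0,T)\subset\R^n\times\R,
\end{equation}
that is, to the gradient flow of the energy
\begin{equation}\label{energy}
u\mapsto\int_\Omega F(Du)\,dx,
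\end{equation}
where $F\in C^1(\R^n)$ is strictly convex. If $F$ is smooth and $D^2F$ is bounded and uniformly positive, then solutions are smooth by the theory of De Giorgi and Nash, see \cite{LSU}. The gradient is still H\"older continuous for the evolutionary $p$-Laplacian \cite{DF}, where the eigenvalues of $D^2F$ degenerate but remain comparable. The basic question is how much of this follows from convexity alone.

For Lipschitz minimizers of \eqref{energy} the problem was addressed by De Silva and Savin \cite{DS}. They proved $C^1$ regularity in the plane for large classes of strictly convex integrands; see \cite{Lacombe,LT} for recent planar results and \cite{MooneySurvey} for a survey. In the opposite direction, Mooney \cite{Mooney} constructed a strictly convex integrand on $\R^4$, degenerate on a Clifford torus, with a one-homogeneous minimizer that is not $C^1$.

A singular stationary solution leaves the evolutionary problem open: \emph{can a smooth solution to \eqref{eq} lose the continuity of its gradient in finite time?} Indeed, a flow might approach a singular minimizer as $t\to\infty$ and yet be regular at every finite time. Singularities are known to form for parabolic systems \cite{SJM,MooneySystems} and for fully nonlinear parabolic equations \cite{Silvestre}. To our knowledge, no example was available for \eqref{eq}.

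A related question concerns the homogeneous integrands $F=H^p/p$, where $H$ is a norm and $1<p<\infty$. They give the Finsler $p$-Laplace equation
\begin{equation}\label{finsler}
\divergence\big(H(Du)^{p-1}DH(Du)\big)=0
\end{equation}
and, for $p=2$, the heat flow of a normed space. If $H$ is smooth away from the origin and $D^2(H^2)>0$, then solutions to \eqref{finsler} are $C^{1,\alpha}$ for some $\alpha>0$, see \cite{Tolksdorf}. Ohta and Sturm \cite{OS} proved the same for the heat flow and showed that $C^2$ regularity fails in general. Much more is known for the Euclidean norm. The $C^{p'}$-regularity conjecture asserts that for $p>2$ solutions are of class $C^{1,1/(p-1)}$, even with a bounded right-hand side. It was proved in the plane in \cite{ATU} and very recently in every dimension by Lee and Oh \cite{LO}. One may ask whether this exponent, or any positive exponent, is valid for all norms. The integrand in \cite{Mooney} is not homogeneous and does not decide this.

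\vspace{3mm}

We answer both questions. For the first one we consider the Cauchy-Dirichlet problem
\begin{equation}\label{CD}
\begin{cases}
u_t-\divergence DF(Du)=0\quad&\text{in }B\times(0,\infty),\\[1mm]
u=u_0&\text{on }(\overline B\times\{0\})\cup(\partial B\times(0,\infty)),
\end{cases}
\end{equation}
where $B$ is a ball centered at the origin and $u_0$ does not depend on time. The integrand $F\in C^1(\R^n)$ is uniformly convex and has quadratic growth: for some $\nu,L>0$,
\begin{equation}\label{structure}
\xi\mapsto F(\xi)-\frac\nu2|\xi|^2\ \text{ is convex},\qquad |DF(\xi)|\le L|\xi|.
\end{equation}
Our main result is the following.

\begin{Theorem}\label{main}
Let $n=4$. There exist an integrand $F\in C^1(\R^4)$, satisfying \eqref{structure} and smooth outside a quadratic cone, a ball $B$, a datum $u_0\in C^\infty(\overline B)$ and times $0<T_0<T_1$ with the following properties. The unique solution $u$ to \eqref{CD} is Lipschitz continuous in $\overline B\times[0,\infty)$ and
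\begin{enumerate}[\rm (i)]
\item $u\in C^\infty(B\times[0,T_0])$ and $Du$ is continuous in $\overline B\times[0,T_0]$;
\item for every $t\ge T_1$, the function $u(\cdot,t)$ is not differentiable at the origin.
\end{enumerate}
\end{Theorem}

The integrand is explicit. We identify $\R^4$ with the space $\M$ of real $2\times2$ matrices, denote by $\sigma_1\ge\sigma_2\ge0$ the singular values, and set
\begin{equation}\label{schatten}
\|\xi\|_r:=\big(\sigma_1(\xi)^r+\sigma_2(\xi)^r\big)^{1/r},\qquad F_p(\xi):=\frac1p\|\xi\|_r^p .
\end{equation}
The exponent $r$ of the Schatten norm will always satisfy
\begin{equation}\label{range}
1<r\le1+\frac1{36p}.
\end{equation}
The integrand in Theorem \ref{main} is $F_2$, modified in the unit ball so as to be smooth near the origin. For the homogeneous integrands themselves we have the next result. We call a function $u$ \emph{alternating} if
\begin{equation}\label{alternating}
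u(O_1xO_2)=\det(O_1O_2)\,u(x)\qquad\text{for all }O_1,O_2\in O(2).
\end{equation}
An example is the product of $\det x$ and a radial function.

\begin{Theorem}\label{homog}
Let $1<p<\infty$ and let $r$ satisfy \eqref{range}.
\begin{enumerate}[\rm (i)]
\item The minimizer of $\int_{B_1}\|Du\|_r^p\,dx$ with boundary values $\det x$ is Lipschitz continuous, and it is not differentiable at the origin.
\item Let $p=2$ and let $u_0\in C_c^\infty(\M)$ be alternating, nonnegative in $\{\det x>0\}$ and not identically zero. Let $u$ be the $L^2$-gradient flow of $\int_\M F_2(Du)\,dx$ starting from $u_0$. Then, for every $t>0$, the function $u(\cdot,t)$ is not differentiable at the origin.
\end{enumerate}
\end{Theorem}

The flow in (ii) is the heat flow of the normed space $(\M,\|\cdot\|_{r'})$, where $r'=r/(r-1)\ge73$. When $r'$ is an even integer, the unit sphere of this space is strictly convex and real analytic. Our last theorem concerns norms to which the classical theory applies. It shows that no H\"older exponent for the gradient depends on $n$ and $p$ only.

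\begin{Theorem}\label{analytic}
Let $n\ge4$, $1<p<\infty$ and $0<\alpha<1$. There exist a norm $H$ on $\R^n$, real analytic and satisfying $D^2(H^2)>0$ in $\R^n\setminus\{0\}$, and a Lipschitz weak solution to \eqref{finsler} in $B_1$ that is not of class $C^{1,\alpha}$ in any neighborhood of the origin. In particular, for every $p>2$ the $C^{p'}$-regularity conjecture fails in this class of norms, already with zero right-hand side.
\end{Theorem}

\begin{Remark}
Theorem \ref{main} extends to $n>4$ by taking the integrand $F(\xi)+|\zeta|^2/2$, $\zeta\in\R^{n-4}$, and regarding $u$ as a function on $B\times(\R/\mathbb Z)^{n-4}$. Our method does not cover the dimensions two and three. We have not tried to optimize the range \eqref{range}.
\end{Remark}

\subsection{Ideas and technical tools}
We never construct an exact singular solution. Alternating solutions vanish on the cone $\{\det x=0\}$, which is the cone over the Clifford torus. Hence it is enough to bound them from below on one side of the cone. This use of symmetry and barriers goes back to Bombieri, De Giorgi and Giusti \cite{BDG}, and the same cone appears for anisotropic area functionals in the works of Morgan \cite{Morgan} and of Mooney and Yang \cite{MY}.

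Our barrier is the one-homogeneous function $w=\det x/\|x\|_m$. For $m=2$ it is, up to an isometry and a constant factor, the minimizer of \cite{Mooney}. The new point is that, for suitable $m$ and $r$, it satisfies
\[
\divergence DF_p(Dw)\ge c\sqrt w\qquad\text{in }\{\det x>0,\ \sigma_1(x)<1\},
\]
see Proposition \ref{key}. The right-hand side is \emph{sublinear} in $w$. Therefore $w-\theta(t)$ is a subsolution in its positivity set if $\theta'=-c\sqrt\theta$, and such a function $\theta$ vanishes in finite time. This is why the singularity is reached and not only approached.

To start the comparison we use a second barrier, which is radial with respect to the dual norm. The gradients of both barriers stay away from zero, so that we are free to regularize $F_2$ near the origin. This freedom produces the initial interval of smoothness.

\section{Preliminary material: notation, matrix norms, comparison}

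\subsection{Notation}\label{notation}
The letter $c$ stands for a positive constant, not necessarily the same at each occurrence. We endow $\M$ with the scalar product $\langle x,y\rangle=\tr(x^Ty)$ and with the Euclidean norm $|x|=\|x\|_2$; balls $B_R$ are Euclidean and centered at the origin. We denote by $I$ the identity matrix and set
\[
\Cone:=\{\det x=0\},\qquad \M_+:=\{\det x>0\},\qquad \U:=\{x\in\M_+:\sigma_1(x)<1\}.
\]
The set $\M_+$ is connected. Every $x\in\M_+$ can be written as $O_1\diag(\sigma_1,\sigma_2)O_2$ with $O_1,O_2\in O(2)$ and $\det(O_1O_2)=1$. On $\M_+$ we use the variable
\[
z:=\sigma_2/\sigma_1\in(0,1].
\]

A function $F$ on $\M$ is \emph{invariant} if $F(O_1\xi O_2)=F(\xi)$ for all $O_1,O_2\in O(2)$. Invariant functions are even. Hence, for invariant $F$, the maps $u(x)\mapsto\det(O_1O_2)u(O_1xO_2)$ preserve \eqref{eq} and \eqref{energy}.

Let $J:=\diag(1,-1)$. Since $J\diag(s,0)=\diag(s,0)$, an alternating function $u$ vanishes on $\Cone$, and in particular on the four coordinate axes. Consequently,
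\begin{equation}\label{flat}
\text{if $u$ is alternating and differentiable at $0$, then }u(0)=0\text{ and }Du(0)=0.
\end{equation}

\subsection{Calculus with singular values}
Let $\cof x:=D(\det x)$ be the cofactor matrix. The matrices $x_\pm:=(x\pm\cof x)/2$ are the projections of $x$ onto two orthogonal planes, consisting of the multiples of rotations and of reflections, respectively. We have
\begin{equation}\label{conformal}
|x_\pm|^2=\tfrac12|x|^2\pm\det x,\qquad\text{so that}\qquad |x_\pm|=\frac{\sigma_1\pm\sigma_2}{\sqrt2}\quad\text{in }\M_+ .
\end{equation}

\begin{Lemma}\label{div}
Let $V:\M_+\to\M$ be a smooth, zero-homogeneous field such that $V(O_1xO_2)=O_1V(x)O_2$ whenever $O_1,O_2\in O(2)$ and $\det(O_1O_2)=1$. Then $V(\diag(1,z))=\diag(V_1(z),V_2(z))$ for some smooth functions $V_1,V_2$, and for $0<z<1$
\begin{equation}\label{div.formula}
\sigma_1\divergence V=V_2'-zV_1'+2\,\frac{V_1-zV_2}{1-z^2}.
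\end{equation}
\end{Lemma}

\begin{proof}
The choice $O_1=O_2=J$ shows that $V$ maps diagonal matrices to diagonal matrices. The identity
\[
V=\frac{V_1+V_2}{\sqrt2}\,\frac{x_+}{|x_+|}+\frac{V_1-V_2}{\sqrt2}\,\frac{x_-}{|x_-|}
\]
holds at $\diag(\sigma_1,\sigma_2)$ for $z<1$, and then everywhere in $\{z<1\}$ by equivariance. Polar coordinates in the two planes and \eqref{conformal} give
\[
\divergence V=\frac{\partial V_1}{\partial\sigma_1}+\frac{\partial V_2}{\partial\sigma_2}+\frac{V_1+V_2}{\sigma_1+\sigma_2}+\frac{V_1-V_2}{\sigma_1-\sigma_2},
\]
which is \eqref{div.formula}.
\end{proof}

\subsection{Properties of the Schatten norms}
For $1<q<\infty$ the norm $\|\cdot\|_q$ is invariant and of class $C^1$ away from the origin, see \cite{Lewis}. It is real analytic in $\M\setminus\Cone$, because $\|\xi\|_q^q=\tr(\xi^T\xi)^{q/2}$. For $P,Q\ge0$, not both zero, we have
\begin{equation}\label{DF}
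DF_p\big(\diag(P,Q)\big)=(P^r+Q^r)^{\frac{p-r}r}\diag\big(P^{r-1},Q^{r-1}\big).
\end{equation}
For $1<r\le2$ we have $|\xi|\le\|\xi\|_r\le\sqrt2|\xi|$. Moreover, by the theorem of Ball, Carlen and Lieb \cite{BCL},
\begin{equation}\label{BCL}
\frac{\|\xi+\eta\|_r^2+\|\xi-\eta\|_r^2}2\ge\|\xi\|_r^2+(r-1)\|\eta\|_r^2 .
\end{equation}
This inequality holds for square matrices of any size, and therefore also for rectangular ones. It implies that $F_2$ satisfies \eqref{structure} with $\nu=r-1$, and that $F_p$ is strictly convex for every $p>1$.

\subsection{Solutions and comparison}\label{solutions}
We abbreviate
\[
\Op_Fv:=\divergence DF(Dv).
\]

\begin{Definition}
Let $F\in C^1(\M)$ satisfy \eqref{structure} and let $E\subset\M\times\R$ be open. A function $u\in C(E)$ with $Du\in L^2_{\rm loc}(E)$ is a \emph{subsolution} to \eqref{eq} in $E$ if $u_t\le\Op_Fu$ in the sense of distributions. \emph{Supersolutions} and \emph{solutions} are defined by the reverse inequality and by equality.
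\end{Definition}

We use three classical facts, valid under \eqref{structure}.
\begin{itemize}
\item For $u_0\in C^\infty(\overline B)$, problem \eqref{CD} has a unique weak solution with $u_t\in L^2$ and $u(\cdot,t)-u_0$ bounded in $W^{1,2}_0(B)$. The same holds for the Cauchy problem in $\M$ with $u_0\in C_c^\infty(\M)$. This solution is the $L^2$-gradient flow of \eqref{energy}, see \cite{Brezis}.
\item These solutions are continuous for positive times, and the solution to \eqref{CD} is continuous in $\overline B\times[0,\infty)$, see \cite{AS} and \cite[Chapter V]{LSU}.
\item Let $u\ge0$ be a solution in $\D\times(0,\infty)$, with $\D$ open and connected. If $u(\cdot,t_0)\not\equiv0$, then $u>0$ in $\D\times(t_0,\infty)$. This follows from the Harnack inequality of \cite{AS}.
\end{itemize}
By uniqueness, if $F$ is invariant and $u_0$ is alternating, then $u(\cdot,t)$ is alternating for every $t$.

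The following comparison principle is proved as in \cite[Section 2]{BL}. We recall the argument, since we impose the differential inequalities only on a subset of the cylinder.

\begin{Lemma}[Comparison principle]\label{comparison}
Let $F$ satisfy \eqref{structure}, let $\D\subset\M$ be open and bounded, and let $u,v\in C(\overline\D\times[t_1,t_2])$. Suppose that $u$ is a supersolution and $v$ is a subsolution in the open set $E:=\{v>u\}\cap(\D\times(t_1,t_2))$. If $v\le u$ on $\overline\D\times\{t_1\}$ and on $\partial\D\times(t_1,t_2)$, then $v\le u$ in $\overline\D\times[t_1,t_2]$.
\end{Lemma}

\begin{proof}
Fix $\eps>0$ and set $\chi(t):=(t_2-\eps-t)_+$. The function $(v-u-\eps)_+\chi$ has compact support in $E$. After a mollification in time we may use it as a test function in the difference of the two inequalities. This gives
\[
\frac12\int_{t_1}^{t_2-\eps}\!\!\int_\D(v-u-\eps)_+^2\,dx\,dt+\iint_{\{v>u+\eps\}}\big\langle DF(Dv)-DF(Du),Dv-Du\big\rangle\chi\,dx\,dt\le0 .
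\]
The second integral is nonnegative by convexity, so the first one vanishes. We conclude by letting $\eps\to0$.
\end{proof}

We also need a stationary version for homogeneous integrands.

\begin{Lemma}\label{elliptic}
Let $F\in C^1(\M)$ be invariant, strictly convex and homogeneous of degree $p>1$. The minimizer $u$ of $\int_{B_1}F(Du)\,dx$ in $\det+W^{1,p}_0(B_1)$ is alternating, Lipschitz continuous in $\overline B_1$, and solves $\Op_Fu=0$. Moreover, let $\D:=B_1\cap\M_+$ and let $v\in C(\overline\D)\cap C^1(\D)$ satisfy $\Op_Fv\ge0$ in $\D$ and $v\le\det$ on $\partial\D$. Then $v\le u$ in $\D$.
\end{Lemma}

\begin{proof}
The minimizer is unique, hence alternating, and it solves the Euler-Lagrange equation. Smooth boundary data on a ball satisfy the bounded slope condition, so that $u$ is Lipschitz continuous by the Hilbert-Haar theory \cite[Chapter 1]{Giusti}. In particular $u=\det$ on all of $\partial\D$. Testing with $(v-u-\eps)_+$ and using the strict monotonicity of $DF$, we get $D(v-u-\eps)_+=0$ almost everywhere in $\D$. Since this test function has compact support, it vanishes for every $\eps>0$.
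\end{proof}

\section{An explicit stationary subsolution}

In this section $1<p<\infty$ and $r$ satisfies \eqref{range}. We set
\begin{equation}\label{parameters}
m:=4p+1,\qquad b:=(m+1)(r-1).
\end{equation}
Since $m+1\le6p$, we have $0<b\le1/6$. We define
\begin{equation}\label{w}
w(x):=\frac{\det x}{\|x\|_m}=\big(\sigma_1^{-m}+\sigma_2^{-m}\big)^{-1/m}\qquad\text{for }x\in\M_+ .
\end{equation}
This function is smooth and one-homogeneous in $\M_+$, and
\begin{equation}\label{w.bounds}
\tfrac12\sigma_2\le w\le\sigma_2 .
\end{equation}
In particular it extends continuously by zero to $\Cone$. Differentiating \eqref{w} at $x=\diag(\sigma_1,\sigma_2)$ we find
\begin{equation}\label{Dw}
Dw=\diag(P,Q),\qquad Q=Q(z):=(1+z^m)^{-\frac{m+1}m},\qquad P=P(z):=z^{m+1}Q(z).
\end{equation}
As $m\ge5$, we have $1/3<2^{-6/5}\le Q\le1$. Thus
\begin{equation}\label{Dw.lower}
Dw\text{ is invertible and }|Dw|>\tfrac13\qquad\text{in }\M_+,
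\end{equation}
and $DF_p(Dw)$ is a smooth field in $\M_+$.

\begin{Proposition}\label{key}
With $c_p:=3^{1-p}/8$ we have
\begin{equation}\label{key1}
\Op_{F_p}w\ge c_p\,\frac{z^b}{\sigma_1}\qquad\text{in }\M_+ .
\end{equation}
In particular,
\begin{equation}\label{key2}
\Op_{F_p}w\ge c_p\sqrt w\qquad\text{in }\U .
\end{equation}
\end{Proposition}

\begin{proof}
By continuity it suffices to consider $0<z<1$. We apply Lemma \ref{div} to $V=DF_p(Dw)$. Since $(m+1)r=m+1+b$, formulas \eqref{DF} and \eqref{Dw} give
\[
V_1=\mu z^b,\qquad V_2=\mu,\qquad\text{where}\quad\mu(z):=Q^{p-1}\big(1+z^{m+1+b}\big)^{\frac{p-r}r}.
\]
Note that $\mu\ge3^{1-p}/2$, because $(p-r)/r>-1$. By \eqref{div.formula},
\begin{equation}\label{first}
\frac{\sigma_1}\mu\,\Op_{F_p}w=\frac{\mu'}\mu\big(1-z^{1+b}\big)-bz^b+2\,\frac{z^b-z}{1-z^2}.
\end{equation}
Writing $p-1=(r-1)+(p-r)$, we compute
\begin{align*}
\frac{\mu'}\mu&=-(m+1)(p-1)\frac{z^{m-1}}{1+z^m}+(m+1)(p-r)\frac{z^{m+b}}{1+z^{m+1+b}}\\
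&=-b\,\frac{z^{m-1}}{1+z^m}-(m+1)(p-r)\frac{z^{m-1}(1-z^{1+b})}{(1+z^m)(1+z^{m+1+b})}.
\end{align*}
Inserting this into \eqref{first} yields
\begin{align*}
\frac{\sigma_1}\mu\,\Op_{F_p}w&=2\,\frac{z^b-z}{1-z^2}-b\,\frac{z^b+z^{m-1}}{1+z^m}-(m+1)(p-r)\frac{z^{m-1}(1-z^{1+b})^2}{(1+z^m)(1+z^{m+1+b})}\\
&=:E_1-E_2-E_3 .
\end{align*}

We estimate the three terms separately. By concavity, $1-y^a\ge a(1-y)$ for $a,y\in(0,1)$. Taking $y=z^2$ and $a=(1-b)/2$, we obtain
\[
E_1=2z^b\,\frac{1-z^{1-b}}{1-z^2}\ge(1-b)z^b .
\]
Since $m-1\ge b$, we have $E_2\le2bz^b$. For the last term we use
\[
z^{m-1}\le z^bz^{m-2},\qquad 1-z^{1+b}\le\tfrac76|\log z|,\qquad z^{m-2}|\log z|^2\le\frac4{e^2(m-2)^2}.
\]
As $(7/6)^2\cdot4/e^2<1$, the choice of $m$ gives
\[
E_3\le\frac{(m+1)(p-1)}{(m-2)^2}\,z^b=\frac{4p^2-2p-2}{16p^2-8p+1}\,z^b\le\frac{z^b}4 .
\]
Altogether, $E_1-E_2-E_3\ge(3/4-3b)z^b\ge z^b/4$, and \eqref{key1} follows from the lower bound for $\mu$. Finally, in $\U$ we have $w\le\sigma_2\le\sigma_1<1$, so that
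\[
\frac{z^b}{\sigma_1}=\frac{\sigma_2^b}{\sigma_1^{1+b}}\ge w^b\ge\sqrt w .
\]
This proves \eqref{key2}.
\end{proof}

\section{Two moving barriers}

Throughout this section $p=2$ and $r$ satisfies \eqref{range}. We assume that $F\in C^1(\M)$ satisfies \eqref{structure} and
\begin{equation}\label{outside}
F(\xi)=F_2(\xi)\qquad\text{for }|\xi|\ge1 .
\end{equation}
Recall that $DF_2$ is odd and one-homogeneous.

\subsection{Reaching the vertex}
The next lemma contains the mechanism of singularity formation.

\begin{Lemma}\label{vertex}
Let $\D\subset\U$ be open and let $u\in C(\overline\D\times[t_1,t_2])$ be a nonnegative solution to \eqref{eq} in $\D\times(t_1,t_2)$. If $u\ge3w$ on $\partial\D\times(t_1,t_2)$, then
\[
u(x,t)\ge3w(x)\qquad\text{for }x\in\D\text{ and }t_1+48\le t\le t_2 .
\]
\end{Lemma}

\begin{proof}
Set
\[
v(x,t):=3\big(w(x)-\theta(t)\big),\qquad\theta(t):=\Big(1-\frac{t-t_1}{48}\Big)_+^2 .
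\]
Then $\theta'=-\sqrt\theta/24=-c_2\sqrt\theta$. Since $\theta(t_1)=1\ge w$ and $\theta\ge0$, we have $v\le u$ on the initial and on the lateral boundary. By \eqref{Dw.lower} we have $|Dv|>1$, so that $\Op_Fv=3\Op_{F_2}w$ by \eqref{outside}. In the set $\{v>u\}$ we have $w>\theta$, and \eqref{key2} gives there
\[
v_t=3c_2\sqrt\theta\le3c_2\sqrt w\le\Op_Fv .
\]
Lemma \ref{comparison} implies $v\le u$, and $\theta$ vanishes for $t\ge t_1+48$.
\end{proof}

\subsection{Linear growth away from the vertex}
To verify the lateral condition in Lemma \ref{vertex} we need a bound of Hopf type along the cone. We set
\[
\rho(x):=\|x-I\|_{r'},\qquad r':=\frac r{r-1},\qquad\W:=\{\rho<1\}.
\]

\begin{Lemma}\label{geometry}
We have $\W\subset\M_+$, and $|x|=1$ for every $x\in\overline\W\cap\Cone$. Moreover,
\begin{equation}\label{hopf.linear}
\rho=1-s\quad\text{and}\quad\rho^{-3}-1\ge3s\qquad\text{at }x=\diag(1,s),\quad 0<s<1 .
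\end{equation}
\end{Lemma}

\begin{proof}
Let $x\in\Cone$ and let $e$ be a unit vector with $xe=0$. Then $(I-x)e=e$, so that $\rho(x)\ge\sigma_1(I-x)\ge1$. Hence the convex set $\W$, which contains $I$, does not meet $\Cone$ and lies in $\M_+$. If in addition $\rho(x)=1$, then $\sigma_1(I-x)=1$ and $\sigma_2(I-x)=0$. This forces $I-x=e\otimes e$ and $|x|=1$. Formula \eqref{hopf.linear} is immediate.
\end{proof}

\begin{Lemma}\label{hopf}
Let $\rho_0>0$, let $\D\subset\{\rho_0\le\rho<1\}$ be open and let $u\in C(\overline\D\times[t_1,t_2])$ be a nonnegative solution to \eqref{eq} in $\D\times(t_1,t_2)$. If $u\ge\rho^{-3}-1$ on $\partial\D\times(t_1,t_2)$, then
\[
u(x,t)\ge\rho(x)^{-3}-1\qquad\text{for }x\in\D\text{ and }t_1+\tfrac13\rho_0^{-3}\le t\le t_2 .
\]
\end{Lemma}

\begin{proof}
On functions of the dual norm the Finsler Laplacian acts as the radial Laplacian, see for instance \cite{FK}. Indeed, by \eqref{DF}, invariance and $(r-1)(r'-1)=1$, we have
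\[
\|D\rho\|_r=1,\qquad DF_2(D\rho)=\frac{x-I}\rho,\qquad\langle D\rho,x-I\rangle=\rho
\]
for $x\ne I$. Therefore
\[
\Op_{F_2}(\rho^{-3})=\divergence\big(-3\rho^{-5}(x-I)\big)=3\rho^{-5}\ge3\qquad\text{in }\D .
\]
Also $|D(\rho^{-3})|\ge3/\sqrt2>1$ in $\D$, so that we may replace $F_2$ by $F$. Hence
\[
v(x,t):=\rho(x)^{-3}-1-\big(\rho_0^{-3}-3(t-t_1)\big)_+
\]
is a subsolution. It is negative for $t=t_1$ and does not exceed $u$ on the lateral boundary. The claim follows from Lemma \ref{comparison}.
\end{proof}

\section{Approximation by analytic norms}\label{approximation}

Let $1<p<\infty$, let $r$ satisfy \eqref{range} and write $\R^n=\M\times\R^{n-4}$. For $0<\eps\le1$ we define $H_\eps(\xi,\zeta)$ as the Schatten $r$-norm of the matrix with two columns obtained by stacking the blocks $\xi,\ \eps\cof\xi,\ \zeta_1I,\dots,\zeta_{n-4}I$. In other words,
\begin{equation}\label{Heps}
H_\eps(\xi,\zeta)^r=\tr\big(\xi^T\xi+\eps^2(\cof\xi)^T\cof\xi+|\zeta|^2I\big)^{r/2}.
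\end{equation}
The stacked matrix depends linearly and injectively on $(\xi,\zeta)$, so that $H_\eps$ is a norm. The matrix in parentheses in \eqref{Heps} has eigenvalues
\[
\sigma_1^2+\eps^2\sigma_2^2+|\zeta|^2\qquad\text{and}\qquad\sigma_2^2+\eps^2\sigma_1^2+|\zeta|^2 ,
\]
where $\sigma_i=\sigma_i(\xi)$. They are positive unless $(\xi,\zeta)=0$. Hence $H_\eps$ is real analytic in $\R^n\setminus\{0\}$, and there $D^2(H_\eps^2)>0$ by \eqref{BCL}. We set
\[
G_\eps(\xi):=\frac1pH_\eps(\xi,0)^p\qquad\text{for }\xi\in\M .
\]
This integrand satisfies the assumptions of Lemma \ref{elliptic}. The next result shows that the error made in replacing $F_p$ by $G_\eps$ is absorbed by a slight increase in the homogeneity of $w$.

\begin{Proposition}\label{power}
For every $\delta>0$ there exists $\eps\in(0,1]$ such that $\Op_{G_\eps}(w^{1+\delta})\ge0$ in $\M_+$.
\end{Proposition}

\begin{proof}
By the homogeneity of $G_\eps$,
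\[
\Op_{G_\eps}(w^{1+\delta})=\big((1+\delta)w^\delta\big)^{p-1}\Big[\Op_{G_\eps}w+(p-1)\delta\,\frac{H_\eps(Dw,0)^p}w\Big].
\]
We have $H_\eps(Dw,0)\ge|Dw|>1/3$ and $w\le z\sigma_1$. It is therefore enough to prove
\begin{equation}\label{goal}
\sigma_1\Op_{G_\eps}w+\frac{(p-1)3^{-p}\delta}z\ge0\qquad\text{in }\M_+ .
\end{equation}

We first show that
\begin{equation}\label{uniform}
|\sigma_1\Op_{G_\eps}w|\le c\qquad\text{for }0<z\le\tfrac12,
\end{equation}
where here and below $c$ depends only on $p$ and $r$. Consider
\[
f(P,Q):=G_\eps\big(\diag(P,Q)\big)=\frac1p\big(S_1^r+S_2^r\big)^{p/r},
\]
with $S_1:=(P^2+\eps^2Q^2)^{1/2}$ and $S_2:=(Q^2+\eps^2P^2)^{1/2}$, in the range $0<P\le Q$, $1/3\le Q\le1$. There we have
\[
P\le S_i\le\sqrt2,\qquad S_2\ge\tfrac13,\qquad|DS_i|\le1,\qquad|D^2S_i|\le c/S_i .
\]
It follows that $|Df|\le c$ and $|D^2f|\le c/P$. Denoting partial derivatives by subscripts, we have Euler's relations $Pf_{1i}+Qf_{2i}=(p-1)f_i$. Using them first with $i=1$ and then with $i=2$, we improve the last bound to
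\[
P|f_{11}|+|f_{12}|+|f_{22}|\le c .
\]
Now apply Lemma \ref{div} to $V=DG_\eps(Dw)$, for which $V_i(z)=f_i(P(z),Q(z))$. By \eqref{Dw} we have $|P'|+|Q'|\le c$ and $z|P'|\le cP$. Thus
\[
|V_1|+|V_2|\le c,\qquad|V_2'|=|f_{12}P'+f_{22}Q'|\le c,\qquad z|V_1'|=z|f_{11}P'+f_{12}Q'|\le c,
\]
and \eqref{uniform} follows from \eqref{div.formula}.

By \eqref{uniform} there exists $z_0\in(0,1/2]$, independent of $\eps$, such that \eqref{goal} holds for $z\le z_0$. It remains to treat $z\ge z_0$, and by homogeneity we may assume $\sigma_1=1$. The set $\{x\in\M_+:\sigma_1=1,\ \sigma_2\ge z_0\}$ is compact, and $Dw$ maps it into a compact set of invertible matrices. Near the latter set, $G_\eps\to F_p$ in $C^2$ as $\eps\to0$ by \eqref{Heps}. Hence $\Op_{G_\eps}w\to\Op_{F_p}w$ uniformly on the former. By \eqref{key1} the limit is at least $c_pz_0^b$, so that \eqref{goal} holds for small $\eps$.
\end{proof}

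\section{Conclusion}

\subsection{Proof of Theorem \ref{main}}
We take $p=2$, fix $r$ as in \eqref{range} and let $B:=B_R$ with $R:=5/4$.

\subsubsection*{Step 1: the integrand}
Let $\vartheta\in C^\infty(\R)$ be even and convex, with $\vartheta(s)=|s|$ for $|s|\ge1/16$. The regularized maximum
\[
M(s_1,s_2):=\tfrac12\big(s_1+s_2+\vartheta(s_1-s_2)\big)
\]
is smooth, convex and nondecreasing in each variable. It satisfies $M(s_1+h,s_2+h)=M(s_1,s_2)+h$, and it equals $\max\{s_1,s_2\}$ when $|s_1-s_2|\ge1/16$. We define
\[
F(\xi):=M\Big(F_2(\xi),\ \tfrac14|\xi|^2+\tfrac18\Big).
\]
Both arguments remain convex after subtracting $\frac{r-1}2|\xi|^2$, and $DF$ is a convex combination of their gradients. Hence $F$ is of class $C^1$ and satisfies \eqref{structure}. It is invariant, and it satisfies \eqref{outside} because $F_2(\xi)\ge|\xi|^2/2$. Finally, $F$ is a quadratic polynomial near the origin. So $F$ is smooth in an open set $\mathcal R$ containing $0$ and all invertible matrices.

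\subsubsection*{Step 2: the datum}
By Lemma \ref{geometry}, all points of $\Cone\cap(\overline\W\cup\overline\U)$ satisfy $|x|\le1<R$. Thus
\[
K:=\partial B\cap(\overline\W\cup\overline\U)
\]
is a compact subset of $\M_+$, and $\det\ge\kappa$ on $K$ for some $\kappa>0$. Choose a nonnegative $\beta\in C^\infty(\R)$ with
\[
\beta(s)=0\quad\text{for }s\le\tfrac12(R^2+\kappa),\qquad\beta(s)=1000\quad\text{for }s\ge\tfrac12R^2+\kappa,
\]
and set
\[
u_0(x):=\beta\big(|x_+|^2\big)-\beta\big(|x_-|^2\big).
\]
By \eqref{conformal}, $u_0$ is smooth and alternating, $u_0\ge0$ in $\overline B\cap\M_+$, and $u_0=1000$ on $K$. Near each point of $\overline B$ at least one of the two terms vanishes identically, since $|x_+|^2+|x_-|^2\le R^2$. Therefore $Du_0(x)$ is a multiple of $x_+$ or of $x_-$, and so it is zero or invertible. This means that
\begin{equation}\label{regular.range}
S:=Du_0(\overline B)\ \text{ is a compact subset of }\mathcal R .
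\end{equation}

Let $u$ be the solution to \eqref{CD}. It is alternating and hence vanishes on $\Cone$. Comparison with zero in $B\cap\M_+$ gives $u\ge0$ there.

\subsubsection*{Step 3: the singularity}
In $\overline B$ we have
\[
\rho\ge\frac{|x-I|}{\sqrt2}\ge\frac{\sqrt2-R}{\sqrt2}>\frac1{10}.
\]
We apply Lemma \ref{hopf} with $\D=B\cap\W$, $\rho_0=1/10$ and $t_1=0$. Its lateral condition holds because $\rho^{-3}-1=0$ on $\partial\W$, while $u=1000\ge\rho^{-3}$ on $\partial B\cap\overline\W\subset K$. We obtain $u\ge\rho^{-3}-1$ in $B\cap\W$ for $t\ge334$. By \eqref{hopf.linear} and \eqref{alternating},
\[
u\ge3\sigma_2\ge3w\qquad\text{on }\{x\in B\cap\M_+:\sigma_1=1\}\times[334,\infty).
\]

Next we apply Lemma \ref{vertex} with $\D=B\cap\U$ and $t_1=334$. Every point of $\partial\D$ not covered by the last display lies either in $\Cone$, where $u=w=0$, or in $K$, where $u=1000\ge3w$. Hence $u\ge3w$ in $B\cap\U$ for $t\ge T_1:=382$. In particular, by \eqref{w.bounds},
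\[
u(sI,t)\ge\tfrac32s\qquad\text{for }0<s\le\tfrac12\text{ and }t\ge T_1 .
\]
In view of \eqref{flat}, this proves (ii).

\subsubsection*{Step 4: smoothness for small times}
We replace $F$ by a smooth integrand that agrees with it near $S$. By \eqref{regular.range} there is $\eta\in C_c^\infty(\mathcal R)$ equal to one near $S$. Let $F^h$ be the standard mollification of $F$ at scale $h$ and set
\[
\widehat F:=F^h+\eta\,(F-F^h).
\]
We have $D^2F^h\ge r-1$, and the second term tends to zero in $C^2$ as $h\to0$. So, for small $h$, the function $\widehat F$ is smooth and uniformly convex, and it equals $F$ near $S$. Moreover, $F_2(\xi)\le|\xi|^2$ gives $\widehat F(\xi)\le\frac32|\xi|^2+c$. For a large constant $\Lambda$, the integrand
\[
\widetilde F(\xi):=M\big(\widehat F(\xi),\,2|\xi|^2-\Lambda\big)
\]
therefore equals $F$ in an open neighborhood $\mathcal N$ of $S$ and is a quadratic polynomial outside a ball. It is smooth and satisfies $c^{-1}\le D^2\widetilde F\le c$. Since $0\in S$, it also satisfies \eqref{structure}.

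Let $\widetilde u$ solve \eqref{CD} with $\widetilde F$ in place of $F$, and let $L_0:=\sup_B|\Op_{\widetilde F}u_0|$. Lemma \ref{comparison} gives $|\widetilde u-u_0|\le L_0t$. Comparing $\widetilde u(x,t+h)$ with $\widetilde u(x,t)\pm L_0h$, we then get $|\widetilde u_t|\le L_0$. Hence, for almost every $t$, the function $\widetilde u(\cdot,t)$ solves a uniformly elliptic equation with right-hand side bounded by $L_0$ and with boundary values $u_0$. The global gradient estimate \cite[Theorem 1]{Lieberman} yields
\[
\|\widetilde u(\cdot,t)\|_{C^{1,\gamma}(\overline B)}\le c
\]
for some $\gamma>0$ and almost every $t\in[0,1]$, and then for every $t\in[0,1]$ by continuity. Interpolating with the bound for $\widetilde u_t$, we see that $D\widetilde u$ is H\"older continuous in $\overline B\times[0,1]$. By Schauder theory, $\widetilde u\in C^\infty(B\times[0,1])$.

Since $D\widetilde u(\cdot,0)$ takes values in $S$, there is $T_0\in(0,1]$ such that $D\widetilde u\in\mathcal N$ in $\overline B\times[0,T_0]$. Thus $\widetilde u$ solves the original equation up to time $T_0$, and $u=\widetilde u$ there by Lemma \ref{comparison}. This proves (i).

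\subsubsection*{Step 5: Lipschitz continuity}
By Step 4 we have $|u(\cdot,h)-u_0|\le L_0h$ for $h\le T_0$. Comparison with time translates gives $|u_t|\le L_0$ for all times.

For $x_0\in\partial B$ and $x\in\overline B$ we have
\[
\big|u_0(x)-u_0(x_0)-\langle Du_0(x_0),x-x_0\rangle\big|\le c|x-x_0|^2\le2c\,\langle x_0,x_0-x\rangle .
\]
So $u_0$ lies between two affine functions that agree with it at $x_0$. Their slopes are bounded by a constant $L_1\ge\sup_B|Du_0|$ independent of $x_0$. Affine functions are solutions, whence $|u(x,t)-u(x_0,t)|\le L_1|x-x_0|$. Comparing $u(x+y,t)$ with $u(x,t)\pm L_1|y|$ in $B\cap(B-y)$, we conclude that $|Du|\le L_1$. \qed

\subsection{Proof of Theorem \ref{homog}}
On $\partial B_1\cap\M_+$ we have $\|x\|_m\ge\sigma_1\ge1/\sqrt2$. Therefore
\begin{equation}\label{sphere}
\tfrac12w\le\det\quad\text{and}\quad w\le1\qquad\text{on }\partial(B_1\cap\M_+).
\end{equation}
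By Proposition \ref{key} and Lemma \ref{elliptic}, the minimizer $u$ in (i) is Lipschitz continuous and alternating, and $u\ge w/2$ in $B_1\cap\M_+$. Thus $u(sI)\ge s/4$ for small $s>0$, and (i) follows from \eqref{flat}.

We turn to (ii). For $t>0$ the function $u(\cdot,t)$ is continuous and alternating, so it vanishes on $\Cone$. Hence $\min\{u,0\}\chi_{\M_+}$ belongs to $W^{1,2}(\M)$ and is an admissible test function. It shows that $\int_{\M_+}\min\{u,0\}^2\,dx$ is nonincreasing in time, so that $u\ge0$ in $\M_+$. Since $u(\cdot,t)\to u_0$ in $L^2$ as $t\to0$, the function $u(\cdot,t)$ is not identically zero in $\M_+$ for small $t$. By the Harnack inequality recalled in Paragraph \ref{solutions},
\[
u>0\qquad\text{in }\M_+\times(0,\infty).
\]

Fix $t_*>0$ and choose $\ell>0$ with $51\ell^2<t_*$. For every $\lambda>0$ the function
\[
v(x,t):=\lambda\,u\big(\ell x,\ t_*+\ell^2(t-51)\big)
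\]
is an alternating solution for the integrand $F_2$, continuous in $\M\times[0,51]$. The set $\{\rho\le1/2\}$ is compact in $\M_+$, so we can choose $\lambda$ such that
\[
v\ge7\qquad\text{in }\{\rho\le\tfrac12\}\times[0,51].
\]
Lemma \ref{hopf}, with $\D=\{1/2<\rho<1\}$ and $\rho_0=1/2$, gives $v\ge\rho^{-3}-1$ in $\D\times[3,51]$. By \eqref{hopf.linear}, these two bounds imply $v(\diag(1,s),t)\ge3s$ for $0\le s\le1$ and $3\le t\le51$. By symmetry, $v\ge3w$ on $\partial\U\times[3,51]$. Lemma \ref{vertex} with $\D=\U$ now yields $v(\cdot,51)\ge3w$ in $\U$. By \eqref{flat} and \eqref{w.bounds}, $u(\cdot,t_*)$ is not differentiable at the origin. \qed

\subsection{Proof of Theorem \ref{analytic}}
Fix $r$ as in \eqref{range}, let $\eps$ be given by Proposition \ref{power} with $\delta=\alpha/2$, and set $H:=H_\eps$. Let $u$ be the minimizer of Lemma \ref{elliptic} for the integrand $G_\eps$. By \eqref{sphere}, that lemma applies to $v=w^{1+\delta}/2$ and gives
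\[
u(sI)\ge\frac12\Big(\frac s2\Big)^{1+\alpha/2}\qquad\text{for }0<s\le\tfrac12 .
\]
If $u$ were $C^{1,\alpha}$ near the origin, then \eqref{flat} would imply $|u(sI)|\le cs^{1+\alpha}$ for small $s$, a contradiction.

Finally, we regard $u$ as a function on $B_1\times\R^{n-4}$ that is independent of the last $n-4$ variables. The field $H(Du)^{p-1}DH(Du)$ is also independent of these variables, and its component in $\M$ is $DG_\eps(Du)$. Its divergence therefore vanishes, and $u$ solves \eqref{finsler} in the unit ball of $\R^n$. \qed

\end{document}
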